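\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\sA}{\mathcal A}\newcommand{\sB}{\mathcal B}\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}\newcommand{\sG}{\mathcal G}\newcommand{\sH}{\mathcal H}
\newcommand{\sL}{\mathcal L}\newcommand{\sM}{\mathcal M}\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}\newcommand{\sV}{\mathcal V}\newcommand{\sW}{\mathcal W}
\newcommand{\bP}{\mathbb P}\newcommand{\bQ}{\mathbb Q}\newcommand{\bR}{\mathbb R}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Hom}{Hom}
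\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\mult}{mult}

\title{Semi-ampleness in positive characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f:(X,\Delta)\to Y$ be a family of log canonically polarized pairs in characteristic $p>0$. If the fibers are sharply $F$-pure and the index is prime to $p$, then $K_{X/Y}+\Delta$ and the pushforwards of its large Cartier multiples were known to be nef. We show that they are semi-ample, over any base of finite type. This extends Keel's theorem on the universal stable curve to all dimensions, and it is false in characteristic zero. Over a projective base we prove the same for Kawamata log terminal fibers, with no assumption on $F$-singularities or on the index. For log canonical fibers the statement about pushforwards fails: for every $p$ there is such a family over $\bP^1$ for which no $f_*\omega_{X/\bP^1}^m$ is nef.
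\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Moduli spaces of canonically polarized varieties are proved to be projective by using the positivity of the relative canonical bundle and of the pushforwards of its powers \cite{Kol90}. In characteristic zero these pushforwards are nef for stable families \cite{Fuj18,KP17}. In positive characteristic, nefness is due to Koll\'ar for stable curves \cite{Kol90}. Patakfalvi proved it in all dimensions for sharply $F$-pure fibers of index prime to $p$ \cite[Theorems 1.5 and 1.6]{Pat14}. Later work weakened the hypotheses: see \cite{PSZ18,Eji17} for weak positivity, \cite{PZ19} for relatively nef log canonical divisors, and \cite{Pat17} for stable surfaces when $p>5$. These results are numerical, or they produce sections only after twisting by an ample line bundle from the base, as in \cite{Eji22}.

For curves more is true. Keel showed that the relative log canonical bundle of the universal stable pointed curve is semi-ample in positive characteristic, although it is not in characteristic zero \cite[Theorem 0.4]{Kee99}. We prove semi-ampleness in every dimension, for the pushforwards as well as for the line bundle. We then ask how far $F$-purity can be weakened. It can be replaced by Kawamata log terminality, but for the pushforwards it cannot be replaced by log canonicity.

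\subsection{Results: normal fibers without boundary}

The base field $k$ is algebraically closed of characteristic $p>0$. A vector bundle $\sV$ is \emph{semi-ample} if some positive power of $\sO_{\bP(\sV)}(1)$ is globally generated. On a projective scheme this implies that $\sV$ is nef.

\begin{thm}\label{thm:simple}
Let $f:X\to Y$ be a flat projective morphism to a projective variety, with normal connected fibers, such that $\omega_{X/Y}^{[r]}$ is an $f$-ample line bundle. Assume that
\begin{enumerate}
\item $p\nmid r$ and the fibers are $F$-pure, or
\item the fibers are klt (see Remark \ref{rem:klt}).
\end{enumerate}
Then $K_{X/Y}$ is semi-ample, and so is $f_*\omega_{X/Y}^{[mr]}$ for all sufficiently divisible $m$.
\end{thm}

\subsection{Results: general form}

We use the setting of \cite[Notation 1.4]{Pat14} with an ample log canonical divisor. The conditions on the index, the singularities and the base are stated separately in each theorem.

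\begin{notation}\label{not:family}
The morphism $f:X\to Y$ is a flat projective morphism of schemes of finite type over $k$. Its fibers are $S_2$, $G_1$ and of pure dimension $n\ge1$. We are given an open set $U\subseteq X$ on which $f$ is Gorenstein, and whose complement has codimension at least two in every fiber. We are also given an integer $r>0$ and a relative effective Cartier divisor $r\Delta$ on $U$, containing no singular codimension one point of a fiber. We assume that $\omega_{U/Y}^r(r\Delta)$ extends to an $f$-ample line bundle $\sL$ on $X$, and we set
\[
\sV_m:=f_*\sL^m=f_*\bigl(\omega_{X/Y}^{[mr]}(mr\Delta)\bigr).
\]
\end{notation}

We call a vector bundle $\sV$ on $Y$ \emph{semi-ample at} a closed point $y$ if, for every point of $\bP(\sV)$ over $y$, some positive power of $\sO(1)$ has a global section not vanishing there.

\begin{thm}\label{thm:Fpure}
In the situation of Notation \ref{not:family}, assume that $p\nmid r$. Let $Y_0\subseteq Y$ be the open set over which the fibers are sharply $F$-pure. Then for all $m\gg0$ the vector bundle $\sV_m$ is semi-ample at every point of $Y_0$. Moreover, $\sL$ and $\sV_m$ for $m\gg0$ are semi-ample in each of the following cases:
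\begin{enumerate}
\item $Y_0=Y$;
\item $Y$ is projective and $Y\setminus Y_0$ is finite.
\end{enumerate}
\end{thm}

Case (1) replaces ``nef'' by ``semi-ample'' in \cite[Theorem 1.6]{Pat14}, and it does not require $Y$ to be proper. Case (2) allows the finitely many exceptional fibers that are excluded there. Nodal pointed curves are sharply $F$-pure with $r=1$, so we also obtain a new proof of Keel's semi-ampleness theorem.

The condition on the index is not needed for the families used in moduli theory when $\Delta=0$. This answers \cite[Question 5.3]{Pat14} for such families.

\begin{thm}\label{thm:index}
In the situation of Notation \ref{not:family}, let $\Delta=0$ and let $r$ be arbitrary. Assume that every $\omega_{X/Y}^{[m]}$ is flat over $Y$ with $S_2$ fibers, and that the fibers of $f$ are $F$-pure. Then $f_*\omega_{X/Y}^{[m]}$ is semi-ample for all $m\gg0$.
\end{thm}

The next theorem assumes nothing about $F$-singularities.

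\begin{thm}\label{thm:klt}
In the situation of Notation \ref{not:family}, assume that $Y$ is projective and that all closed fibers $(X_y,\Delta_y)$ are connected and klt. The integer $r$ is arbitrary. Then $\sL$ is semi-ample, and $\sV_m$ is semi-ample for all sufficiently divisible $m$. If each isomorphism class of pairs occurs only finitely often among the closed fibers, then $\sL$ and these $\sV_m$ are ample.
\end{thm}

\begin{rem}\label{rem:klt}
We do not assume resolution of singularities. A normal pair $(Z,\Delta)$ is \emph{log canonical} if every divisor over $Z$ has non-negative log discrepancy. We call it \emph{klt} if for every effective Cartier divisor $D$ there is an $\varepsilon>0$ such that $(Z,\Delta+\varepsilon D)$ is log canonical. This is equivalent to the usual definition when log resolutions exist, for instance in dimension at most three. It holds for strongly $F$-regular pairs in every dimension.
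\end{rem}

The natural common generalization of these theorems would cover all semi-log canonical fibers. For the pushforwards it is false, and even nefness fails. Thus the family asked for in \cite[Question 5.4]{Pat14} exists.

\begin{thm}\label{thm:example}
For every $p>0$ there is a flat projective morphism $f:X\to\bP^1$ with the following properties. Its fibers are normal log canonical varieties of dimension $11$, the sheaf $\omega_{X/\bP^1}$ is an $f$-ample line bundle, and for every $m\ge1$ the vector bundle $f_*\omega_{X/\bP^1}^m$ has a quotient bundle of degree $-1$.
\end{thm}

We do not decide whether the line bundle $\sL$ is semi-ample for every semi-log canonical family; see Section \ref{sec:questions}.

\subsection{Idea of the proof}

For sharply $F$-pure fibers, multiplication and the trace of Frobenius give surjections
\[
\sV_i\otimes\sV_j\to\sV_{i+j},\qquad \sV_{qm-a}\to F^{e*}\sV_m\qquad(q=p^e,\ a>0).
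\]
Such trace maps are the usual source of nefness \cite{PSZ18,Eji17}. We instead regard them as a tensor on the fibers of finitely many $\sV_j$. Invariant polynomials in this tensor and in a linear functional on $\sV_m$ are global sections of symmetric powers of $\sV_m$. The Hilbert--Mumford criterion reduces the existence of enough invariants to an inequality between weights. That inequality holds because $qm-a<qm$.

For klt fibers the trace need not be surjective, and we study filtrations of the log canonical ring of one fiber that are compatible with it. Each such filtration is dominated by valuations whose weights bound their log discrepancies. We apply this to the Harder--Narasimhan filtration, whose use in characteristic zero goes back to \cite{CP21,XZ20}, and to the filtration comparing two models over a curve, as in \cite{BX19}. The first application gives ampleness and the second gives separatedness. Semi-ampleness follows by passing to a moduli space.

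The counterexample varies a subgroup $\alpha_p$ as in Moret-Bailly's pencil \cite{MB81}. For related pathologies built from cones and from $\alpha_p$-quotients, see \cite{Kol23,Pos24}. In our example the first order neighborhood of a section has a quotient of negative degree, while $K_{X/\bP^1}$ has degree zero on the section.

\subsection{Notation}

The absolute Frobenius morphism is $F$, and $q$ always denotes a power $p^e$. Projective bundles parametrize rank one quotients. Valuations are real valued and trivial on $k$. The coherent sheaf $\omega_{X/Y}^{[j]}$ is the pushforward of $\omega_{U/Y}^j$ to $X$. We often write line bundles additively in intersection numbers.

\subsection{Organization}

Section \ref{sec:background} contains background material, including a result on log discrepancies of arbitrary valuations. Section \ref{sec:Fpure} proves Theorems \ref{thm:Fpure} and \ref{thm:index}, and uses only Section \ref{sec:trace}. Theorems \ref{thm:klt} and \ref{thm:example} are proved in Sections \ref{sec:klt} and \ref{sec:example}. Section \ref{sec:questions} lists open questions.

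\section{Background}\label{sec:background}

\subsection{The trace of Frobenius}\label{sec:trace}

In the situation of Notation \ref{not:family}, let $X^{(q)}$ be the base change of $X$ by $F^e:Y\to Y$. Let $F^e_{X/Y}:X\to X^{(q)}$ be the relative Frobenius, and write $\sF^{(q)}$ for the pullback to $X^{(q)}$ of a sheaf $\sF$ on $X$. For every line bundle $\sF$ on $U$, the Grothendieck trace gives a map
\begin{equation}\label{eq:trace}
(F^e_{X/Y})_*\bigl(\omega_{U/Y}^{1-q}\otimes\sF^q\bigr)\longrightarrow\sF^{(q)},
\end{equation}
compatible with base change \cite[Section 2]{PSZ18}. Sections over $U$ of a $Y$-flat sheaf with $S_2$ fibers of full support extend uniquely to $X$ \cite[Proposition 3.5]{HK04}. The same holds on $X^{(q)}$. Hence, if $q-1=ra$, the inclusion $\sL^{-a}|_U\subseteq\omega_{U/Y}^{1-q}$ yields
\begin{equation}\label{eq:phi}
\phi:(F^e_{X/Y})_*\sL^{-a}\longrightarrow\sO_{X^{(q)}}.
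\end{equation}
A fiber is sharply $F$-pure exactly when the restriction of $\phi$ to it is surjective. In particular $Y_0$ is open.

We also need the trace on a function field $K/k$ of transcendence degree $n$. Put $\omega_K=\Omega^n_{K/k}$, and take products and quotients of forms in $\bigoplus_{l\in\mathbb Z}\omega_K^l$. For $x=(x_1,\dots,x_n)\in(K^*)^n$ set
\[
\delta_x=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n}.
\]
The tuple $x$ is a $p$-basis exactly when $\delta_x\ne0$. In that case each $g\in K$ has a unique expansion $g=\sum_{a\in[0,q)^n}g_{q,a}^q\,x^a$. The trace is the iterated Cartier operator, given by $\Tr^e(gx^{-a}\delta_x)=g_{q,a}\delta_x$. We extend it to pluricanonical forms by $\Tr^e(\eta\xi^q)=\Tr^e(\eta)\xi$, in agreement with \eqref{eq:trace}. On a normal variety, $\Tr^1$ maps $\omega(pD)$ to $\omega(D)$ for every Weil divisor $D$.

\subsection{Slopes on curves}

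For a vector bundle $\sE$ on a smooth projective curve $C$, let $\mu^+(\sE)$ be the supremum of $\deg\sN/\deg\pi$. Here $\pi:C'\to C$ runs over finite covers by smooth curves, and $\sN$ over invertible subsheaves of $\pi^*\sE$. The bundle $\sE$ is nef if and only if $\mu^+(\sE^\vee)\le0$. For a nonzero subsheaf $\sF\subseteq\sE$ we have
\begin{equation}\label{eq:slopes}
\deg\sF\le\rk\sF\cdot\mu^+(\sE),\qquad \mu^+(\sE\otimes\sE')\le\mu^+(\sE)+\mu^+(\sE'),\qquad \mu^+(S^j\sE)\le j\mu^+(\sE).
\end{equation}
Indeed, after a Frobenius pullback the Harder--Narasimhan factors of $\sE$ are strongly semistable, and strong semistability is preserved by tensor operations \cite[Theorems 2.7 and 6.1]{Lan04}.

\subsection{Log discrepancies of valuations}

Let $(Z,\Delta)$ be a normal projective pair of dimension $n$ with function field $K$, such that $\sL=\omega_Z^{[r]}(r\Delta)$ is a line bundle. Let $v$ be a valuation of $K$, and let $\eta\in\omega_K^r$ generate $\sL$ at the center of $v$. Define
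\[
A_{Z,\Delta}(v)=\frac1r\sup_x v(\eta/\delta_x^r)\in\bR\cup\{\infty\},
\]
where $x$ runs over the $p$-bases. This is an expression of Temkin's K\"ahler seminorm \cite{Tem16}; see \cite{Can17} for a related definition by Cartier operators.

If $v=\ord_E$, then every $\delta_x$ has at most a simple pole along $E$, and some $\delta_x$ has a pole. So $A_{Z,\Delta}(\ord_E)$ is the usual log discrepancy. Also $A_{Z,\Delta+D}(v)=A_{Z,\Delta}(v)-v(D)$ for $\bQ$-Cartier $D$. The next result replaces an appeal to resolution of singularities.

\begin{prop}\label{prop:lc}
If $(Z,\Delta)$ is log canonical, then $A_{Z,\Delta}(v)\ge0$ for every valuation $v$ of $K$.
\end{prop}

\begin{proof}
Suppose that $A:=A_{Z,\Delta}(v)<0$. Let $\Spec B_0$ be an affine neighborhood of the center of $v$ on which $\eta$ generates $\sL$. Fix a small $\varepsilon>0$. Choose a $p$-basis $x$ such that $h=\eta/\delta_x^r$ satisfies $v(h)/r\ge A-\varepsilon$, and put $\theta_i=x_i\,\partial/\partial x_i$.

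\emph{Step 1: an estimate for $v$.} Replacing $x_i$ by $g\in K^*$ multiplies $\delta_x$ by $\theta_ig/g$. By the definition of $A$, this gives $v(\theta_ig)\ge v(g)-\varepsilon$. The projection $g\mapsto g_{p,a}^px^a$ is the operator $\prod_i(1-(\theta_i-a_i)^{p-1})$, so it lowers $v$ by at most $n(p-1)\varepsilon$. Since $g_{q,a+pb}=(g_{p,a})_{q/p,b}$ for $a\in[0,p)^n$, induction on $e$ gives
\begin{equation}\label{eq:v}
v(g_{q,a}^qx^a)\ge v(g)-n(q-1)\varepsilon\qquad(g\in K,\ a\in[0,q)^n).
\end{equation}

\emph{Step 2: a finite dimensional space.} Let $D$ be an effective divisor on $Z$ that dominates the sum of the zero divisors of the $x_i$. Put $V=\{g:g\delta_x\in H^0(Z,\omega_Z(D))\}$. For $g\in V$ and $a\in[0,p)^n$, the form $gx^{-a}\delta_x$ is a section of $\omega_Z(pD)$. Hence $V$ is stable under all the maps $g\mapsto g_{q,a}$. (This is the finiteness that underlies Christol's theorem on algebraic power series.) Take $D$ so large that $V$ contains $h$, the $x_i$, and algebra generators of $B_0$. Let $f_1,\dots,f_N$ be these elements together with a basis of $V$ adapted to the filtration defined by $v$.

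\emph{Step 3: a valuation $w$ close to $v$.} As $w$ runs over the valuations of $K$, the vectors $(w(f_j))_j$ form a finite union of rational polyhedral cones \cite[Theorem A]{BG84}. So some valuation has rational values $\beta_j$ on the $f_j$, with $|\beta_j-v(f_j)|\le\varepsilon$ and with $\beta_j\ge0$ whenever $v(f_j)\ge0$.

Let $l$ be a common denominator of the $\beta_j$. For an indeterminate $t$, put $y_j=f_jt^{-l\beta_j}$. The domain $k[t,y_j^{\pm1}]\subset K(t)$ has dimension $n+1$. The element $t$ is not a unit in it, as one sees from the Gauss extension of the valuation just chosen. Take a discrete valuation dominating the local ring at a minimal prime over $t$, normalized to have value $1/l$ on $t$. Let $w$ be its restriction to $K$. Then $w(f_j)=\beta_j$, and $n$ of the $y_j$ have algebraically independent residues. Therefore there are Laurent monomials $z_1,\dots,z_{n-1}$ in the $f_j$, of $w$-value zero, with algebraically independent residues.

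By the choice of the basis, $w\ge v-\varepsilon$ on $V$. Together with \eqref{eq:v} this gives
\begin{equation}\label{eq:w}
w(g_{q,a}^qx^a)\ge w(g)-(2n+2)q\varepsilon\qquad\text{for }g\in\{f_1,\dots,f_N\}.
\end{equation}

\emph{Step 4: Taylor expansion.} Since $K/k(x)$ is finite and separable, $x_i\mapsto x_i(1+T_i)$ extends to a homomorphism $\tau:K\to K[[T_1,\dots,T_n]]$ with $\tau(g)\equiv g$ modulo the $T_i$. For $\alpha\in[0,q)^n$, the coefficient of $T^\alpha$ in $\tau(g)$ is $\sum_a\binom a\alpha g_{q,a}^qx^a$. If $\alpha\ne0$, we can choose such a $q$ with $q\le p|\alpha|$.

Put $\rho=(4n+4)p\varepsilon$. Let $\mathcal T$ be the ring of series $\sum c_\alpha T^\alpha$ with $w(c_\alpha)+\rho|\alpha|\to\infty$, with the Gauss valuation $\min_\alpha(w(c_\alpha)+\rho|\alpha|)$. By \eqref{eq:w}, each $\tau(f_j)$ lies in $\mathcal T$ and its constant term is strictly dominant. So $\tau$ maps $B=k[f_j^{\pm1}]$ into $\mathcal T$. Pulling back the Gauss valuation gives a valuation $w'$ of $K$ with
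\[
w'\le w\ \text{ on }B,\qquad w'(f_j)=w(f_j).
\]
In particular $w'\ge0$ on $B_0$. For a nonzero polynomial $P$ over $k$ we have $0\le w'(P(z))\le w(P(z))=0$. Thus the residue field of $w'$ has transcendence degree at least $n-1$. So $w'$ is trivial or a multiple of a divisorial valuation, and $A_{Z,\Delta}(w')\ge0$.

On the other hand, $\tau(\theta_ig)=(1+T_i)\,\partial\tau(g)/\partial T_i$. Hence $w'(\theta_ig/g)\ge-\rho$ for nonzero $g\in B$, and then for all $g\in K^*$. Every $p$-basis $x'$ therefore satisfies
\[
w'(\delta_{x'}/\delta_x)=w'\bigl(\det(\theta_ix'_j/x'_j)\bigr)\ge-n\rho .
\]
It follows that $A_{Z,\Delta}(w')\le w'(h)/r+n\rho\le A+\varepsilon+n\rho$. This is negative for small $\varepsilon$, a contradiction.
\end{proof}

For a section $s$ of a line bundle, $v(s)$ denotes the value of a local equation at the center of $v$.

\begin{lem}\label{lem:alpha}
Suppose that $(Z,\Delta)$ is klt and $\sL$ is very ample. Then there is an $\alpha>0$ such that $rA_{Z,\Delta}(v)\ge\alpha\,v(s)/m$ for all valuations $v$, all $m\ge1$ and all nonzero $s\in H^0(Z,\sL^m)$.
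\end{lem}

\begin{proof}
Take a finite separable linear projection $\pi:Z\to\bP^n$, of degree $d$. Write $K_Z+\Delta=\pi^*K_{\bP^n}+D_0$, where $D_0$ is the sum of $\Delta$ and the ramification divisor. It is effective and $\bQ$-Cartier. A $p$-basis of $k(\bP^n)$ is a $p$-basis of $K$. So $A_{Z,\Delta}(v)+v(D_0)\ge A_{\bP^n}(v)$, where we also write $v$ for its restriction.

The hypersurface $G=\pi_*\dv(s)$ has degree $md$, and $\dv(s)\le\pi^*G$. If $g$ is a local equation of $G$ at a closed point, then $g^{\lfloor(q-1)/md\rfloor}$ has order less than $q$, so it is not in $\fm^{[q]}$. By Fedder's criterion $(\bP^n,G/md)$ is $F$-pure, hence log canonical \cite[Theorem 3.3]{HW02}. Choose $\varepsilon>0$ with $(Z,\Delta+\varepsilon D_0)$ log canonical. Applying Proposition \ref{prop:lc} to both pairs gives
\[
\frac{v(s)}{md}\le A_{\bP^n}(v)\le(1+\varepsilon^{-1})A_{Z,\Delta}(v).\qedhere
\]
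\end{proof}

\section{Semi-ampleness for sharply $F$-pure fibers}\label{sec:Fpure}

\subsection{A criterion for semi-ampleness}

\begin{prop}\label{prop:criterion}
Let $Y$ be a scheme of finite type over $k$, and $y\in Y$ a closed point. Let $M$ and $a$ be positive integers with $qM-a\ge M$. Suppose that for all $m\ge M$ we are given vector bundles $\sV_m$ on $Y$ and homomorphisms
\[
\sV_M\otimes\sV_m\to\sV_{M+m},\qquad\sV_{qm-a}\to F^{e*}\sV_m
\]
that are surjective at $y$. Then every $\sV_m$ is semi-ample at $y$.
\end{prop}

\begin{proof}
We may assume that $Y$ is connected. Fix $m$ and an integer $J\ge\max\{m,2qM\}$. Put $V_j=k^{\rk\sV_j}$ and $G=\prod_{j=M}^J\GL(V_j)$. Let $V_j^{(q)}$ be the representation in which a matrix acts through the matrix of the $q$-th powers of its entries. The transition matrices of $F^{e*}\sV_j$ arise from those of $\sV_j$ in the same way. Set
\[
W=\bigoplus_{j=M}^{J-M}\Hom(V_M\otimes V_j,V_{M+j})\ \oplus\ \bigoplus_{j=M}^{2M-1}\Hom\bigl(V_{qj-a},V_j^{(q)}\bigr).
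\]
In local frames of the $\sV_j$, the given homomorphisms form a $W$-valued function on $Y$. A change of frames changes this function by the action of $G$. So a $G$-invariant polynomial on $W\times V_m^\vee$, homogeneous of degree $N$ in the second variable, defines a global section of $S^N\sV_m$, and hence of $\sO_{\bP(\sV_m)}(N)$.

Choose frames at $y$, and let $w\in W$ be the value there. Let $0\ne\ell\in V_m^\vee$ represent a point of $\bP(\sV_m)$ over $y$. We need an invariant as above with $N>0$ that is nonzero at $(w,\ell)$. Disjoint closed invariant subsets are separated by an invariant \cite[Appendix 1.C]{MFK}, and the homogeneous components of an invariant are invariant. It therefore suffices to show that the orbit closure of $(w,\ell)$ misses $W\times\{0\}$.

Suppose that it does not. By \cite[Theorem 1.4]{Kem78} there is a one-parameter subgroup $\rho$ of $G$ such that $\lim_{t\to0}\rho(t)w$ exists and $\lim_{t\to0}\rho(t)\ell=0$. Let $\mu_j$ be the least weight of $\rho$ on $V_j$. The least weight on $V_j^{(q)}$ is $q\mu_j$. Since the first limit exists, no component of $w$ lowers weights. The components are surjective, so
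\[
\mu_{M+j}\ge\mu_M+\mu_j,\qquad q\mu_j\ge\mu_{qj-a}
\]
for the indices occurring in $W$.

Put $\nu=\min_{M\le j<2M}\mu_j/j$. The first inequality gives $\mu_j\ge j\nu$ for $M\le j\le J$, by induction. For an index $j$ attaining the minimum, the second inequality gives $qj\nu\ge(qj-a)\nu$. Thus $\nu\ge0$, and all weights on $V_m^\vee$ are at most zero. This contradicts $\rho(t)\ell\to0$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:Fpure} and \ref{thm:index}}

\begin{proof}[Proof of Theorem \ref{thm:Fpure}]
Choose $q>1$ with $q-1=ra$ for an integer $a$. Then $qM-a\ge M$ for every $M\ge1$. By Serre vanishing and relative regularity, there is an $M$ such that the following hold for all $m\ge M$:
\begin{itemize}
\item $\sV_m$ is locally free and its formation commutes with base change;
\item $\sV_M\otimes\sV_m\to\sV_{M+m}$ is surjective;
\item $\ker\phi\otimes(\sL^m)^{(q)}$ has no higher direct images on $Y$, where $\phi$ is the map \eqref{eq:phi}.
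\end{itemize}
Twisting $\phi$ by $(\sL^m)^{(q)}$ and pushing forward gives a map $\sV_{qm-a}\to F^{e*}\sV_m$. It is surjective over $Y_0$. Proposition \ref{prop:criterion} now gives the first assertion.

In case (1), the Noetherian property shows that a single power of $\sO_{\bP(\sV_m)}(1)$ is globally generated. In case (2), the base locus of a suitable power lies in finitely many fibers of $\bP(\sV_m)\to Y$, where $\sO(1)$ is ample. A line bundle on a projective scheme that is ample on its base locus is semi-ample \cite[Theorem 1.10]{Fuj83}. Finally, for $m\gg0$ the bundle $\sL^m$ is the pullback of $\sO(1)$ by $X\to\bP(\sV_m)$, so $\sL$ is semi-ample too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:index}]
Take $q=p$. The hypothesis on the sheaves $\omega^{[m]}:=\omega_{X/Y}^{[m]}$ lets us extend \eqref{eq:trace} to maps
\[
\phi_m:(F_{X/Y})_*\omega^{[pm-p+1]}\to(\omega^{[m]})^{(p)}.
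\]
On a fiber, $\phi_0$ is the evaluation map $\sH om(F_*\sO,\sO)\to\sO$, which is surjective by $F$-purity. The tensor product of $\phi_0$ with $(\omega^{[m]})^{(p)}$ factors through $\phi_m$. So every $\phi_m$ is surjective.

Up to twisting by powers of $\sL$, there are only $r$ different sheaves $\omega^{[m]}$ and maps $\phi_m$. Hence, as in the previous proof, Proposition \ref{prop:criterion} applies to the bundles $f_*\omega^{[m]}$, with $a=p-1$ and $M$ a large multiple of $r$.
\end{proof}

\section{Semi-ampleness for klt fibers}\label{sec:klt}

\begin{notation}\label{not:klt}
In this section, a \emph{family} is one as in Notation \ref{not:family} whose closed fibers are connected and klt. We shrink $U$ so that it is smooth over $Y$. After replacing $r$ by a multiple, we assume two more conditions for every closed fiber $Z$:
\begin{itemize}
\item $\sL$ embeds $Z$ as a projectively normal variety cut out by quadrics;
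\item $H^i(Z,\sL^m)=0$ for $i,m>0$.
\end{itemize}
All $\sV_m$ with $m\ge0$ are then vector bundles, and their formation commutes with base change.

For a closed fiber $Z$ we put $K=k(Z)$, $R_m=H^0(Z,\sL^m)\subset\omega_K^{rm}$ and $R=\bigoplus_{m\ge0}R_m$. We also put $\gamma(Z)=\alpha/(1+\alpha)$, with $\alpha$ as in Lemma \ref{lem:alpha}.
\end{notation}

\subsection{Filtrations compatible with Frobenius}

A \emph{filtration} of $R$ is a function $\lambda$ from the homogeneous elements of $R$ to $\bR\cup\{\infty\}$ such that $\lambda(0)=\infty$, $\lambda(k^*)=0$, and
\[
\lambda(st)\ge\lambda(s)+\lambda(t),\qquad\lambda(s+t)\ge\min\{\lambda(s),\lambda(t)\}\quad\text{if }\deg s=\deg t.
\]
Its homogenization $\hat\lambda(s)=\lim_N\lambda(s^N)/N$ is again a filtration. It satisfies $\hat\lambda\ge\lambda$ and $\hat\lambda(s^N)=N\hat\lambda(s)$. This construction, and the localization used below, are the standard smoothing procedures for seminorms \cite[1.3.2]{BGR}.

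\begin{defn}
A filtration $\lambda$ is \emph{compatible with Frobenius} if there are a nonzero $\zeta\in\omega_K^h$, a constant $c_0$, and infinitely many $q=p^e$ with $r\mid q-1+h$, such that
\[
q\lambda(s)\ge\lambda(t)-c_0
\]
for all homogeneous $s,t\in R$ of positive degree with $s=\Tr^e(\zeta t)$.
\end{defn}

\begin{prop}\label{prop:filtration}
Let $\lambda$ be compatible with Frobenius, and assume that $\hat\lambda$ is finite on nonzero elements. Let $T$ be the supremum of $\lambda(t)/\deg t$ over nonzero homogeneous $t$ of positive degree. Then $T\ge0$, and there is a nonzero homogeneous $u\in R$ of positive degree such that
\[
\hat\lambda(s)\ge\gamma(Z)\,T\deg s\qquad\text{for all homogeneous }s\in uR.
\]
\end{prop}

\begin{proof}
Choose $u$ so that on $Z_u=\{u\ne0\}$ the variety is smooth, $\Delta$ vanishes, and $\zeta$ has neither zeros nor poles. Consider the following condition on a filtration $\nu$:
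\begin{equation}\tag{$*$}
r\,\nu(s)\ge\nu\bigl((s/\delta_x)^r\bigr)\quad\text{whenever $s\in R$ is homogeneous, $\delta_x\ne0$ and $(s/\delta_x)^r\in uR$.}
\end{equation}

\emph{Step 1: $\hat\lambda$ satisfies $(*)$.} Let $s\neq0$ be as in $(*)$, and put $t=(s/\delta_x)^r$. For the allowed values of $q$, write $q-1=ra+j$ with $0\le j<r$. The remainder $j$ does not depend on $q$.

The form $s/\delta_x$ is regular on $Z_u$, because its $r$-th power is. So $z=s(s/\delta_x)^j/\zeta$ is regular on $Z_u$. Its degree as a pluricanonical form is divisible by $r$, hence $z\in R[1/u]$. Choose $N$ with $t^Nz\in R$. Since $\Tr^e(\delta_x)=\delta_x$, we have
\[
s=\Tr^e\bigl(\delta_x(s/\delta_x)^q\bigr)=\Tr^e\bigl(\zeta\cdot t^{a-N}\cdot t^Nz\bigr).
\]
For large $q$ this gives $q\lambda(s)\ge\lambda(t^{a-N})+\lambda(t^Nz)-c_0$. Dividing by $q$ and letting $q\to\infty$, we obtain $\hat\lambda(s)\ge\lambda(s)\ge\hat\lambda(t)/r$.

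\emph{Step 2: a multiplicative filtration.} Fix a nonzero homogeneous $s_0\in uR$. Let $\mathcal S$ be the set of filtrations $\nu\ge\hat\lambda$ that satisfy $(*)$, $\nu(s^N)=N\nu(s)$ for all $s$, and $\nu(s_0)=\hat\lambda(s_0)$. This set contains $\hat\lambda$ and is closed under suprema of chains. So it has a maximal element $\nu$.

For homogeneous $g$ with $\nu(g)<\infty$, define the increasing limit
\[
\nu_g(s)=\lim_N\bigl(\nu(g^Ns)-N\nu(g)\bigr).
\]
Then $\nu_g\ge\nu$ is a filtration that is homogeneous under powers. It satisfies $(*)$, as one sees by applying $(*)$ to $g^Ns$. Moreover $\nu_g(g)=\nu(g)$ and $\nu_g(gs)=\nu(g)+\nu_g(s)$.

Taking $g=s_0$ shows that $\nu_{s_0}\in\mathcal S$. Hence $\nu_{s_0}=\nu$, and $\nu(s_0s)=\nu(s_0)+\nu(s)$ for all $s$. This implies $\nu_g(s_0)=\nu(s_0)$ for every $g$, so $\nu_g=\nu$. Therefore $\nu(gs)=\nu(g)+\nu(s)$ for all homogeneous $g$ and $s$.

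\emph{Step 3: $\nu$ is finite on nonzero elements.} The elements with $\nu=\infty$ span a homogeneous prime ideal that does not contain $u$. Suppose that it is nonzero. It then defines a proper subvariety $Z'\subset Z$ meeting $Z_u$. At a smooth closed point $z$ of $Z'\cap Z_u$, choose regular parameters $x_1,\dots,x_n$ of $Z$ with $x_1|_{Z'}=0$.

The rational section $\delta_x^{-r}$ of $\sL^{-1}$ is regular at $z$ and vanishes along $Z'$. Clearing denominators, we find a homogeneous $s\in R$ with $s(z)\ne0$ and $(s/\delta_x)^r\in uR$. Then $\nu(s)<\infty$ and $\nu((s/\delta_x)^r)=\infty$, contradicting $(*)$.

\emph{Step 4: the log discrepancy.} The function $\nu$ now extends multiplicatively to the nonzero elements of all $\omega_K^{rm}$. It restricts to a valuation $v$ of $K$. Let $\eta$ generate $\sL$ at the center of $v$, and put $b=\nu(\eta)$. Then $\nu(s)=v(s)+mb$ for $s\in R_m$.

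For any $p$-basis $x$ there is a nonzero $s$ with $(s/\delta_x)^r\in uR$, so $(*)$ gives $\nu(\delta_x^r)\ge0$. Hence $b\ge v(\eta/\delta_x^r)$ for all $x$. By Proposition \ref{prop:lc},
\[
b\ge rA_{Z,\Delta}(v)\ge0 .
\]
For nonzero $t\in R_m$, Lemma \ref{lem:alpha} gives $\lambda(t)\le v(t)+mb\le mb(1+\alpha^{-1})$. Thus $b\ge\gamma(Z)T$. Finally $\hat\lambda(s_0)=\nu(s_0)\ge b\deg s_0$. This proves the inequality, and also that $T\ge0$.
\end{proof}

\subsection{Families over curves}

Let $f:X\to C$ be a family over a smooth curve, and let $Z$ be the fiber over a closed point $0$. The variety $X$ is normal. Choose $0\le j<r$ such that $r\mid q-1+j$ for infinitely many $q$, and for these put $a=(q-1+j)/r$.

Fix an integer $i\ge0$, a line bundle $\sA$ on $C$, and a section $\tilde\zeta$ of $\omega_{X/C}^{[j]}\otimes\sL^i\otimes f^*\sA$ whose restriction $\zeta$ to $Z\cap U$ is nonzero. On $U$ we have $\omega_{U/C}^j\otimes\sL^{qm-a}\subseteq\omega_{U/C}^{1-q}\otimes\sL^{qm}$. So multiplication by $\tilde\zeta$, followed by \eqref{eq:trace}, gives maps
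\begin{equation}\label{eq:Psi}
\Psi:\sV_{qm-a-i}\otimes\sA^{-1}\longrightarrow F^{e*}\sV_m .
\end{equation}
On the fibers at $0$, the map $\Psi$ is $t\mapsto\Tr^e(\zeta t)\otimes1$.

If $C$ is projective, define
\[
T(f)=\sup\{\deg\sN/m:\ m\ge1,\ \sN\subseteq\sV_m\text{ invertible}\}.
\]
It is finite, as one sees by intersecting effective divisors with a power of an ample divisor. Taking norms of sections shows that a finite base change multiplies $T(f)$ by its degree. The $r$-th power of a section of $\omega_{X/C}^{[l]}\otimes\sL^m$ is a section of $\sL^{l+rm}$ when $l\ge0$. Consequently
\begin{equation}\label{eq:upper}
\mu^+\bigl(f_*(\omega_{X/C}^{[l]}\otimes\sL^m)\bigr)\le(m+l/r)\,T(f)\qquad(l\ge0,\ m\ge1).
\end{equation}

\begin{prop}\label{prop:curve}
If $C$ is projective, then $T(f)\ge0$ and $\sL-\gamma(Z)T(f)\,Z$ is nef.
\end{prop}

\begin{proof}
For $s\in R_m$, let $\lambda(s)$ be the supremum of $\deg\sN/q$ over all $q$ and all maps $\sN\to F^{e*}\sV_m$ from a line bundle whose image in the fiber at $0$ contains $s\otimes1$.

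Multiplication of sections gives $\lambda(st)\ge\lambda(s)+\lambda(t)$. For sums, represent two elements by $\sN_1$ and $\sN_2$ with the same, arbitrarily large, $q$. A line bundle of degree $\min\{\deg\sN_1,\deg\sN_2\}-2g(C)$ maps to both of them by maps that are isomorphisms at $0$. The loss $2g(C)/q$ tends to zero, so $\lambda$ is a filtration. The maps \eqref{eq:Psi} show that it is compatible with Frobenius, with $c_0=\deg\sA$.

The $q$-th power map $F^{e*}\sV_m\to\sV_{qm}$ gives $\lambda(s)\le mT(f)$ for $s\ne0$. Since a line subbundle of $\sV_m$ is nonzero in the fiber at $0$, the number $T$ of Proposition \ref{prop:filtration} equals $T(f)$. In particular $T(f)\ge0$. Let $u$ be the element given by that proposition.

Fix $\beta<\gamma(Z)T(f)$ and an integral curve $\Gamma\subset X$. We show that $(\sL-\beta Z)\cdot\Gamma\ge0$. We may assume that $\Gamma$ dominates $C$. Cut $X$ by $n-1$ general hypersurfaces of large degree through $\Gamma$, and take a component. This gives an integral surface that contains $\Gamma$ and meets $Z\cap\{u=0\}$ in a finite set. Let $S$ be its normalization, $S_0$ the fiber of $S$ over $0$, and $\Gamma'\subset S$ a curve over $\Gamma$. Choose $x\in\Gamma'\cap S_0$, and choose $t\in R_1$ that vanishes neither at $x$ nor on any component of $S_0$.

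For $s=ut^N$ we have $\hat\lambda(s)>\beta\deg s$. By the definition of $\lambda$ and the $q$-th power map, there is an effective $\bQ$-Cartier divisor $D_N$ on $X$ with
\[
D_N\equiv\sL-\beta_NZ,\qquad\beta_N>\beta,\qquad D_N|_Z=\frac{\dv(u)+N\dv(t)}{\deg u+N}.
\]
The local intersection number of $D_N|_S$ and $S_0$ at $x$ is $O(1/N)$. It bounds the coefficient $a_N$ of $\Gamma'$ in $D_N|_S$, so $a_N\to0$. Using Mumford's intersection product on $S$, we get
\[
(\sL-\beta Z)\cdot\Gamma'\ge D_N\cdot\Gamma'\ge a_N(\Gamma')^2\longrightarrow0.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:separated}
Let $X\to C$ and $X'\to C$ be two families, with the same $r$, over a smooth curve. Every isomorphism of the families of pairs over $C\setminus\{0\}$ extends over $C$.
\end{prop}

\begin{proof}
Let $\pi$ be a uniformizer at $0$. The stalks $\Lambda_m$ and $\Lambda'_m$ of $\sV_m$ and $\sV'_m$ at $0$ are lattices in the same space of relative pluricanonical forms. By symmetry it suffices to prove $\Lambda_m\subseteq\Lambda'_m$ for all $m$, since then the relative section rings agree.

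For $s\in R_m=\Lambda_m/\pi\Lambda_m$, let $\lambda(s)$ be the supremum of the integers $l$ such that $s$ lifts to $\Lambda_m\cap\pi^l\Lambda'_m$. This is a filtration. In a basis adapted to both lattices one sees that pulling them back by $F^e$ multiplies its values by $q$.

Trivialize $\sA$ near $0$, and choose $c_0$ so that $\pi^{c_0}\tilde\zeta$ is regular along $X'_0$ as well. Then $\Psi$ maps $\Lambda_{qm-a-i}$ into $F^{e*}\Lambda_m$, and $\pi^{c_0}\Lambda'_{qm-a-i}$ into $F^{e*}\Lambda'_m$. So $\lambda$ is compatible with Frobenius.

Let $E=X'_0$, and let $\xi\in Z$ be the center of $\ord_E$ on $X$. Let $\eta$ generate $\sL$ at $\xi$, and let $\kappa$ be the order of $\eta$ along $E$ as a rational section of $\sL'$. For $\tilde s\in\Lambda_m$ we have
\begin{equation}\label{eq:lattice}
\tilde s\in\pi^l\Lambda'_m\iff\ord_E(\tilde s/\eta^m)+m\kappa\ge l .
\end{equation}
So we must show that $\kappa\ge0$.

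By the Izumi--Rees inequality \cite{Ree89}, on the excellent normal local ring $\sO_{X,\xi}$ the valuation $\ord_E$ is at most a constant multiple of the $\fm_\xi$-adic order. That order can only increase on restriction to $Z$. Let $w$ be a divisorial valuation of $K$ centered at $\xi$, or the trivial valuation if $\xi$ is the generic point of $Z$. Then \eqref{eq:lattice} gives a constant $c$ with $\lambda(s)\le c\,w(s)+m\kappa$ for all $s\in R_m$. The same bound holds for $\hat\lambda$, so Proposition \ref{prop:filtration} applies. If $t\in R_1$ does not vanish at $\xi$, we obtain
\[
0\le\hat\lambda(ut^N)\le c\,w(u)+(\deg u+N)\kappa\qquad\text{for all }N.
\]
Hence $\kappa\ge0$.
\end{proof}

The bundle $\sV_1$ need not be nef. The next lemma uses the normality of the fibers to bound its degree.

\begin{lem}\label{lem:degree}
If $C$ is projective, then $\deg\sV_1\ge-c_1T(f)$, where $c_1\geq0$ depends only on $r$ and on the Hilbert polynomial of the fibers.
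\end{lem}

\begin{proof}
Put $T=T(f)$ and $\sE_m=f_*(\omega_{X/C}^{[1]}\otimes\sL^m)$. Multiplying by the $(r-1)$-st power of one section shows that $\rk\sE_m\le\rk\sV_{rm+1}$. Let $\bar Z$ be the generic fiber over the perfect closure of $k(C)$. Let $W_m\subseteq H^0(\bar Z,\omega_{\bar Z}\otimes\sL^m)$ be the image of $\Tr^e$ on $H^0(\bar Z,\omega_{\bar Z}\otimes\sL^{qm})$ for $e\gg0$. A finite base change multiplies both sides of the desired inequality by its degree. So we may assume that $W_{n+1}$ and $W_{n+2}$ come from subbundles $\sW\subseteq\sE_{n+1}$ and $\sW'\subseteq\sE_{n+2}$. These have three properties.

First, $\sV_1\cdot\sW\subseteq\sW'$, because $s\Tr^e(w)=\Tr^e(s^qw)$.

Second, $W_{n+1}$ generates $\omega_{\bar Z}\otimes\sL^{n+1}$ on the smooth locus. This is Keeler's argument \cite{Kee08}. By Serre vanishing, $(F^e_*\omega_{\bar Z})\otimes\sL^{n+1}$ is $0$-regular for $e\gg0$, hence globally generated, and the trace is surjective on the smooth locus.

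Third, $\sW$ and $\sW'$ are nef. Indeed, $\sL$ is nef by Proposition \ref{prop:curve}, and $\sL+Z$ is ample. By Fujita vanishing there is a line bundle $\sN$ on $C$ such that $\sE_l\otimes\sN$ is globally generated for all $l\gg0$. The relative trace $\sE_{q(n+1)}\to F^{e*}\sW$ is generically surjective. So $F^{e*}\sW\otimes\sN$ is generically globally generated for all $e\gg0$, which implies that $\sW$ is nef. The same argument applies to $\sW'$.

Put $\sH=\sW^\vee\otimes\sW'$, and consider the complex
\[
0\longrightarrow\sV_1\longrightarrow\sH\longrightarrow(\sW^\vee)^{\otimes2}\otimes f_*\bigl(\omega_{X/C}^{[2]}\otimes\sL^{2n+3}\bigr).
\]
The last map sends $h$ to $w_1\otimes w_2\mapsto h(w_1)w_2-h(w_2)w_1$. The complex is generically exact. Indeed, an element of the kernel is multiplication by a rational section of $\sL$. That section is regular on the smooth locus by the second property, and so everywhere by normality. The map $\sV_1\to\sH$ is injective on every fiber, because the fibers of $f$ are integral. So the complex is exact.

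By \eqref{eq:slopes}, \eqref{eq:upper} and the nefness of $\sW$ and $\sW'$,
\[
\deg\sH\ge-\rk\sW'\cdot\deg\sW\ge-(n+2)\rk\sH\cdot T,\qquad\deg(\sH/\sV_1)\le(2n+5)\rk\sH\cdot T .
\]
Subtracting gives the result.
\end{proof}

\subsection{Ampleness}

Let $f:X\to Y$ be a family whose fibers all have the same Hilbert polynomial. Put $N=\rk\sV_1$ and $d=r(n+1)+1$. On $U$ the Jacobian
\[
s_0\wedge\dots\wedge s_n\longmapsto s_0^{n+1}\,d(s_1/s_0)\wedge\dots\wedge d(s_n/s_0)
\]
is a surjection $f^*\bigwedge^{n+1}\sV_1\to\omega_{U/Y}\otimes\sL^{n+1}$. Take its $r$-th tensor power and compose with $\omega_{U/Y}^r\to\sL$. Together with multiplication, this gives a surjection
\[
S^d\sV_1\oplus\Bigl(\textstyle\bigwedge^{n+1}\sV_1\Bigr)^{\otimes r}\longrightarrow\sV_d .
\]
On the frame bundle $P\to Y$ of $\sV_1$, it defines a $\GL_N$-equivariant morphism $\psi:P\to\Gr$ to a Grassmannian. The Pl\"ucker bundle pulls back to $\det\sV_d$.

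The point $\psi(b)$ determines the embedded fiber in $\bP^{N-1}$. It also determines the map $\omega^r\to\sO(1)$ on the smooth locus, whose divisor is $r\Delta$. (The boundary is encoded by such a map in \cite{KP17}.) So two frames have the same image exactly when they correspond under an isomorphism of the fibers as pairs, and this isomorphism is unique.

The following is a variant of Koll\'ar's ampleness lemma \cite[3.9]{Kol90}.

\begin{prop}\label{prop:ample}
If $Y$ is proper and $\psi$ is quasi-finite, then $\sL$ is ample, $Y$ is projective, and $\sV_m$ is ample for all $m\gg0$.
\end{prop}

\begin{proof}
Let $Q=X\times_YP$ and $\sB=\sL\otimes f^*\det\sV_d$. The morphism $Q\to\Gr\times\bP^{N-1}$ is quasi-finite, so the pullback of $\sB$ to $Q$ is ample. Fix a closed point $x\in X$. For some $l>0$, finitely many sections generate $\fm_x\sO_Q\otimes\sB^l$.

The pushforward of $\sO_P$ to $Y$ is $\varinjlim_i\bigoplus_jS^j(\sV_1^{\oplus N})\otimes(\det\sV_1)^{-i}$. So these sections combine to a section $\sigma$ of a finite direct sum $\sE$ of bundles
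\[
f^*\bigl(S^j(\sV_1^{\oplus N})\otimes(\det\sV_1)^{-i}\bigr)\otimes\sB^l\qquad(i,j\ge0),
\]
and the zero set of $\sigma$ is $\{x\}$.

Let $\Gamma\subset X$ be an integral curve through $x$, with normalization $C$. Let $T$ be the invariant $T(f_C)$ of the family pulled back to $C$. That family has a section on which $\sL$ has degree $\sL\cdot\Gamma$, and one of its fibers is $Z=X_{f(x)}$. By Proposition \ref{prop:curve},
\[
0\le\gamma(Z)T\le\sL\cdot\Gamma .
\]
The section $\sigma|_C$ is nonzero, and its zero divisor has degree at least $\mult_x\Gamma$. By \eqref{eq:slopes}, \eqref{eq:upper} and Lemma \ref{lem:degree}, there is a constant $c$ independent of $\Gamma$ with
\[
\mult_x\Gamma\le\mu^+(\sE|_C)\le l\,\sL\cdot\Gamma+cT\le\bigl(l+c/\gamma(Z)\bigr)\,\sL\cdot\Gamma .
\]
Thus $\sL$ is nef and has positive Seshadri constant at every closed point. Blowing up a smooth point of a subvariety $V\subseteq X$ and applying Kleiman's theorem gives $\sL^{\dim V}\cdot V>0$. So $\sL$ is ample by the Nakai--Moishezon criterion.

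The morphism from $Y$ to the Hilbert scheme of $X$ is injective, hence finite, so $Y$ is projective. Let $\sA$ be very ample on $Y$. For $i>0$ and $m\gg0$, Serre vanishing gives
\[
H^i(Y,\sV_m\otimes\sA^{-1-i})=H^i(X,\sL^m\otimes f^*\sA^{-1-i})=0 .
\]
Hence $\sV_m\otimes\sA^{-1}$ is globally generated, and $\sV_m$ is ample.
\end{proof}

\subsection{Proof of Theorem \ref{thm:klt}}

We may assume that $Y$ is connected. We may also assume that it is reduced, since ampleness and semi-ampleness are insensitive to nilpotents in characteristic $p$ \cite[Lemma 1.4]{Kee99}. Let $H=\psi(P)\subseteq\Gr$.

\emph{Step 1: families from maps to $H$.} Let $B$ be reduced, and let $B\to\Gr$ send closed points into $H$. Let $\mathcal Q$ be the pullback of the universal quotient. The kernel of $S^dk^N\otimes\sO_B\to\mathcal Q$ cuts out a subscheme $X_B\subset\bP^{N-1}_B$. Its fibers have constant Hilbert polynomial, so it is flat over $B$, and $\mathcal Q$ is the pushforward of $\sO_{X_B}(d)$.

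The other component of the quotient map gives $(\bigwedge^{n+1}k^N)^{\otimes r}\otimes\sO_{X_B}\to\sO_{X_B}(d)$. On the smooth locus over $B$, this map factors through the $r$-th power of the Jacobian. Indeed, that locus is reduced, and the factorization holds on every closed fiber. We obtain a map $\omega^r\to\sO(1)$ that is nonzero on each fiber. So $X_B\to B$ is a family with a frame of $\sV_1$. The construction is functorial and $\GL_N$-equivariant, and for $B=P$ it returns the original family.

\emph{Step 2: $H$ is locally closed.} Extend $\psi$ to a proper morphism $\bar\psi:\bar P\to\Gr$, where $P$ is open and dense in $\bar P$. It suffices to show that the closed set $\bar\psi(\bar P\setminus P)$ does not meet $H$.

Suppose that it does. Then there is a smooth pointed curve $(B,0)\to\bar P$ such that $B\setminus\{0\}$ maps to $P$, while $0$ maps to a point of $\bar P\setminus P$ over $H$. Step 1 gives a framed family over $B$. Since $Y$ is proper, $B\setminus\{0\}\to Y$ extends to $B$ and gives a second family. The two families agree away from $0$, so they are isomorphic by Proposition \ref{prop:separated}. The frame of the first family then extends $B\setminus\{0\}\to P$ to a morphism $B\to P$. This contradicts the separatedness of $\bar P$.

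\emph{Step 3: the moduli stack.} Give $H$ its reduced structure. Step 1, Proposition \ref{prop:separated} and the valuative criterion show that $\GL_N\times H\to H\times H$ is proper. It is affine, hence finite. So $\sM=[H/\GL_N]$ has finite diagonal, and the fibers of $f$ have finite automorphism groups. If moreover the isomorphism classes of fibers are finite, then $\psi$ is quasi-finite. Proposition \ref{prop:ample} then proves the last assertion of the theorem.

In general, $\sM$ carries a family whose pullback by $Y\to\sM$ is $f$. This morphism is surjective, so $\sM$ is proper. By \cite[Theorem 2.7]{EHKV} there is a finite surjection $Y'\to\sM$ from a scheme, which is necessarily proper. The frame bundle of $Y'$ is finite over $H$. Proposition \ref{prop:ample} shows that $\sV_m$ is ample on $Y'$ for all $m\gg0$.

\emph{Step 4: descent.} Fix such an $m$. The stack $\bP_\sM(\sV_m)$ has finite diagonal, so it has a proper coarse moduli space $\Pi$ \cite{KM97}. A power of $\sO(1)$ descends to a line bundle $\sN$ on $\Pi$. Indeed, \'etale locally on $\Pi$ the stack is the quotient by a finite locally free groupoid, and the norm of a section that is nonzero on an orbit is an invariant local generator of a power.

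The pullback of $\sN$ by the finite surjection $\bP_{Y'}(\sV_m)\to\Pi$ is ample. So $\sN$ is ample by the Nakai--Moishezon criterion for algebraic spaces \cite[3.11]{Kol90}. Pulling back along $\bP_Y(\sV_m)\to\Pi$ shows that $\sV_m$ is semi-ample on $Y$. Restricting to $X\subseteq\bP_Y(\sV_m)$ shows that $\sL$ is semi-ample. \qed

\section{A family with log canonical fibers}\label{sec:example}

In this section we prove Theorem \ref{thm:example}. We first construct a family $W\to\bP^1$ with the required behavior along a section. We then make the relative canonical bundle relatively ample. Homogeneous coordinates on $\bP^1$ are $t_1,t_2$.

\subsection{The construction}

Let $\xi$ be the tautological class on $\bP(\sO\oplus\sO(1)^{\oplus3})\to\bP^1$, and let $\varphi$ be the class of a fiber. There are fiber coordinates $w\in H^0(\xi)$ and $z_0,z_1,z_2\in H^0(\xi-\varphi)$. Let $B'$ be defined by a smooth cubic form in $z_0,z_1,z_2$ that is transversal to the line $z_0=0$. It is a bundle of cubic cones, and $K_{B'/\bP^1}=-\xi$. The vertices form a section $\sigma_B$ with $\xi\cdot\sigma_B=0$.

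Let $B\to B'$ be the blow-up of the three disjoint sections $\{w=z_0=0\}$. Then $[w:t_1z_0:t_2z_0]$ defines a morphism $\beta:B\to\bP^2$ that contracts $\sigma_B$. The class $M_B=\xi+\beta^*\sO(1)$ is globally generated, ample over $\bP^1$, and of degree zero on $\sigma_B$. The blow-up $\tilde B$ of $\sigma_B$ is smooth over $\bP^1$. If $\Gamma_B$ is its exceptional divisor, then $K_{\tilde B/\bP^1}+\Gamma_B$ is the pullback of $K_{B/\bP^1}$.

Let $E$ be a supersingular elliptic curve, $\partial$ a nonzero invariant vector field on it, and $E'=E/\alpha_p$. The torsor $E\to E'$ is locally of the form $x^p=g$. So near each point of $E$ there is a function $x$ with $\partial x=1$.

Let $\tilde S'=\bP_{E'}(\sO\oplus\sN)$ with $\sN$ ample, and let $\tilde S=\tilde S'\times_{E'}E$. Contracting the negative sections gives normal projective cones $S'$ and $S$, and a finite morphism $S\to S'$. The group $\alpha_p$ acts freely on $\tilde S$ and preserves the negative section. It therefore acts on $S$, through a vector field $\partial_S$ that preserves the ideal of the vertex $s$.

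Let $\sG\subset\alpha_p^3\times\bP^2$ be the subgroup scheme of height one whose Lie algebra is the tautological line. Through $\beta$ it acts on $S\times E^2\times B$ over $B$. Above $[a_0:a_1:a_2]$ it is generated by $a_0\partial_S+a_1\partial_1+a_2\partial_2$, where $\partial_1,\partial_2$ are the copies of $\partial$ on $E^2$. Define
\[
W=(S\times E^2\times B)/\sG,
\]
and let $\sigma\subset W$ be the image of $\{s\}\times\{0\}\times\sigma_B$.

The variety $W$ is normal, has dimension $7$, and is finite over $S'\times E'^2\times B$. Pull back $M_B$ and very ample classes from the other factors, and take their sum. This gives a globally generated line bundle $M$ on $W$ that is ample over $\bP^1$ and satisfies $M\cdot\sigma=0$.

\begin{lem}\label{lem:W}
The family $W\to\bP^1$ has the following properties.
\begin{enumerate}
\item Its fibers are normal, and $\omega_{W/\bP^1}$ is a line bundle of degree zero on $\sigma$.
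\item Each fiber $W_t$ has a resolution $\tilde W_t$ with a reduced simple normal crossing divisor $\Gamma_t$ such that $K_{\tilde W_t}+\Gamma_t$ is the crepant pullback of $K_{W_t}$.
\item There is a closed subscheme $\Sigma\subset W$ supported on $\sigma$ with $\sO_\Sigma\cong\sO_{\bP^1}\oplus\sO_{\bP^1}(-1)$, where the second summand is an ideal of square zero.
\end{enumerate}
\end{lem}

\begin{proof}
The action is free outside $\{s\}\times E^2\times\beta^{-1}([1:0:0])$. Where it is free, the quotient commutes with base change.

Near the remaining locus, work over the chart $t_1\ne0$, with $t=t_2/t_1$; the other chart is symmetric. There $B$ is a product with the $t$-line, and $\beta=[1:z:tz]$ for a function $z$ on the fiber. So $\sO_W$ is the kernel of
\[
D=\partial_S+z(\partial_1+t\partial_2).
\]
Choose local functions $x_1,x_2$ on the two copies of $E$ with $\partial_ix_i=1$. In the \'etale coordinates $x_1$ and $x_2-tx_1$, we have $D=\partial_S+z\,\partial/\partial x_1$, which does not involve $t$. So the quotient commutes with restriction to the fibers here too. Each $W_t$ is thus the quotient of a normal variety, and it is normal.

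Let $\sA=(E^3\times\tilde B)/\sG$. It is the pullback to $\tilde B$ of an abelian scheme over $\bP^2$, whose Hodge line bundle we denote by $\Lambda$. The first projection induces a morphism $\sA\to E'$, and
\[
\tilde W:=(\tilde S\times E^2\times\tilde B)/\sG=\sA\times_{E'}\tilde S'.
\]
This is a $\bP^1$-bundle over $\sA$ with disjoint sections $\Gamma_0$ and $\Gamma_\infty$, where $\Gamma_0$ comes from the negative section. Let $\Gamma$ be the sum of $\Gamma_0$ and the preimage of $\Gamma_B$. Then $(\tilde W,\Gamma)$ is log smooth over $\bP^1$, and
\[
K_{\tilde W/\bP^1}+\Gamma\sim K_{B/\bP^1}+\beta^*\Lambda-\Gamma_\infty,
\]
with pullbacks understood.

The right side is pulled back from a Cartier divisor on $W$, because $\Gamma_\infty$ comes from a Cartier divisor on $S'$ that misses the vertex. This divisor has degree zero on $\sigma$. On every fiber, $\tilde W\to W$ contracts $\Gamma$ and is an isomorphism elsewhere. Pushing forward proves (1) and (2).

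For (3), take $x_1,x_2$ vanishing at the origin. Let
\[
\Sigma_0=\{s\}\times\Spec(\sO_{E^2,0}/\fm^2)\times\sigma_B,\qquad\sO_{\Sigma_0}=\sO_{\bP^1}\oplus\sO_{\bP^1}x_1\oplus\sO_{\bP^1}x_2,
\]
and let $\Sigma$ be the scheme-theoretic image of $\Sigma_0$ in $W$. Suppose that $Dg=0$. Restrict this equation to $\{s\}\times E^2\times B$, where $z$ is a nonzerodivisor. This gives $(\partial_1+t\partial_2)g=0$ there. Hence, if $g|_{\Sigma_0}=g_0+g_1x_1+g_2x_2$, then $g_1+tg_2=0$. Conversely, $x_2-tx_1$ and the functions on $\bP^1$ are killed by $D$. Therefore
\[
\sO_\Sigma=\sO_{\bP^1}\oplus\ker\bigl((t_1,t_2):\sO_{\bP^1}^{\oplus2}\to\sO_{\bP^1}(1)\bigr)=\sO_{\bP^1}\oplus\sO_{\bP^1}(-1).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:example}}

Call a form of degree $8$ on $\bP^6$ \emph{bad} if, at some point, it vanishes to order at least two and its quadratic term is a product of two linear forms. At a fixed point this imposes $7+(21-11)=17$ conditions. So the bad forms make up a closed cone of codimension at least $11$, and some $8$-dimensional linear space of forms meets this cone only in $0$.

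This space defines a flat family of hypersurfaces $\mathcal Z\subset\bP^7\times\bP^6\to\bP^7$. Each point of each member is either smooth or has an irreducible quadric as its tangent cone. In particular the members are normal and connected. Each local equation $g$ satisfies $g^{q-1}\notin\fm^{[q]}$, because an irreducible quadratic form becomes a product of two independent linear forms on a general plane.

Choose $q>1$ such that $\omega_{W/\bP^1}\otimes M^q$ is very ample over $\bP^1$. Since $\dim W=7$, eight general sections generate $M$. Their $q$-th powers define a morphism $W\to\bP^7$. Put
\[
X=W\times_{\bP^7}\mathcal Z\subset W\times\bP^6,
\]
with its projection $f:X\to\bP^1$. The morphism $X\to W$ is flat with normal connected fibers. So the fibers of $f$ are normal varieties of dimension $6+5=11$. By adjunction,
\[
\omega_{X/\bP^1}\cong\bigl((\omega_{W/\bP^1}\otimes M^q)\boxtimes\sO_{\bP^6}(1)\bigr)\big|_X ,
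\]
which is very ample over $\bP^1$.

The fiber $X_t$ is log canonical. Indeed, it has the crepant birational model $\tilde W_t\times_{\bP^7}\mathcal Z$, with boundary the pullback of $\Gamma_t$. This model is a hypersurface $\{G=0\}$ in the smooth variety $\tilde W_t\times\bP^6$. Locally, $\Gamma_t$ is defined by a product $y$ of distinct coordinates on $\tilde W_t$. For every power $q'$ of $p$, the element $G^{q'-1}$ contains a monomial in the coordinates of $\bP^6$ alone, with all exponents less than $q'$. Hence $(yG)^{q'-1}\notin\fm^{[q']}$. By Fedder's criterion the model is $F$-pure, so it is log canonical \cite[Theorem 3.3]{HW02}.

Finally, $M\cdot\sigma=0$, and $q$-th powers kill the nilpotents of $\sO_\Sigma$. So $\Sigma$ maps to a reduced point of $\bP^7$. A point of $\mathcal Z$ above it gives an embedding $\Sigma\subset X$. The line bundle $\omega_{X/\bP^1}$ has degree zero on $\Sigma_{\mathrm{red}}$. By Lemma \ref{lem:W}(3), the rank two bundle $f_*(\omega_{X/\bP^1}^m|_\Sigma)$ has degree $-1$. The scheme $\Sigma$ meets every fiber in length two, so relative very ampleness shows that
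\[
f_*\omega_{X/\bP^1}^m\longrightarrow f_*\bigl(\omega_{X/\bP^1}^m|_\Sigma\bigr)
\]
is surjective for every $m\ge1$. \qed

\section{Questions}\label{sec:questions}

Theorem \ref{thm:example} concerns only the pushforwards. The main question that we leave open is the following.

\begin{question}
In the situation of Notation \ref{not:family}, suppose that $Y$ is projective and all fibers are semi-log canonical. Is $\sL$ semi-ample?
\end{question}

Along the vertices of a family of cones over Calabi--Yau varieties, $K_{X/Y}$ is their Hodge line bundle. A positive answer would therefore include a semi-ampleness theorem for such Hodge bundles.

\begin{question}
Do the statements about $\sL$ in Theorems \ref{thm:Fpure} and \ref{thm:klt} remain true if $\sL$ is only $f$-semi-ample?
\end{question}

\begin{question}
What is the smallest fiber dimension of a family as in Theorem \ref{thm:example}?
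\end{question}

\begin{thebibliography}{EHKV01}
\small

\bibitem[BG84]{BG84} R. Bieri and J. R. J. Groves, \emph{The geometry of the set of characters induced by valuations}, J. Reine Angew. Math. 347 (1984).

\bibitem[BX19]{BX19} H. Blum and C. Xu, \emph{Uniqueness of K-polystable degenerations of Fano varieties}, Ann. of Math. 190 (2019).

\bibitem[BGR84]{BGR} S. Bosch, U. G\"untzer and R. Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.

\bibitem[Can17]{Can17} E. Canton, \emph{Berkovich log discrepancies in positive characteristic}, arXiv:1711.03002.

\bibitem[CP21]{CP21} G. Codogni and Zs. Patakfalvi, \emph{Positivity of the CM line bundle for families of K-stable klt Fano varieties}, Invent. Math. 223 (2021).

\bibitem[EHKV01]{EHKV} D. Edidin, B. Hassett, A. Kresch and A. Vistoli, \emph{Brauer groups and quotient stacks}, Amer. J. Math. 123 (2001).

\bibitem[Eji17]{Eji17} S. Ejiri, \emph{Weak positivity theorem and Frobenius stable canonical rings of geometric generic fibers}, J. Algebraic Geom. 26 (2017).

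\bibitem[Eji22]{Eji22} S. Ejiri, \emph{Notes on direct images of pluricanonical bundles}, arXiv:2210.05157.

\bibitem[Fno18]{Fuj18} O. Fujino, \emph{Semipositivity theorems for moduli problems}, Ann. of Math. 187 (2018).

\bibitem[Fta83]{Fuj83} T. Fujita, \emph{Semipositive line bundles}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 30 (1983).

\bibitem[HW02]{HW02} N. Hara and K.-i. Watanabe, \emph{F-regular and F-pure rings vs.\ log terminal and log canonical singularities}, J. Algebraic Geom. 11 (2002).

\bibitem[HK04]{HK04} B. Hassett and S. J. Kov\'acs, \emph{Reflexive pull-backs and base extension}, J. Algebraic Geom. 13 (2004).

\bibitem[Kee99]{Kee99} S. Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. 149 (1999).

\bibitem[KM97]{KM97} S. Keel and S. Mori, \emph{Quotients by groupoids}, Ann. of Math. 145 (1997).

\bibitem[Klr08]{Kee08} D. S. Keeler, \emph{Fujita's conjecture and Frobenius amplitude}, Amer. J. Math. 130 (2008).

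\bibitem[Kem78]{Kem78} G. R. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).

\bibitem[Kol90]{Kol90} J. Koll\'ar, \emph{Projectivity of complete moduli}, J. Differential Geom. 32 (1990).

\bibitem[Kol23]{Kol23} J. Koll\'ar, \emph{Families of stable 3-folds in positive characteristic}, \'Epijournal G\'eom. Alg\'ebrique 7 (2023).

\bibitem[KP17]{KP17} S. J. Kov\'acs and Zs. Patakfalvi, \emph{Projectivity of the moduli space of stable log-varieties and subadditivity of log-Kodaira dimension}, J. Amer. Math. Soc. 30 (2017).

\bibitem[Lan04]{Lan04} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).

\bibitem[MB81]{MB81} L. Moret-Bailly, \emph{Familles de courbes et de vari\'et\'es ab\'eliennes sur $\bP^1$, II}, Ast\'erisque 86 (1981).

\bibitem[MFK94]{MFK} D. Mumford, J. Fogarty and F. Kirwan, \emph{Geometric invariant theory}, third edition, Springer, 1994.

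\bibitem[Pat14]{Pat14} Zs. Patakfalvi, \emph{Semi-positivity in positive characteristics}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014). Numbering follows the 2012 preprint, arXiv:1208.5391.

\bibitem[Pat17]{Pat17} Zs. Patakfalvi, \emph{On the projectivity of the moduli space of stable surfaces in characteristic $p>5$}, arXiv:1710.03818.

\bibitem[PSZ18]{PSZ18} Zs. Patakfalvi, K. Schwede and W. Zhang, \emph{$F$-singularities in families}, Algebr. Geom. 5 (2018).

\bibitem[PZ19]{PZ19} Zs. Patakfalvi and M. Zdanowicz, \emph{On the Beauville--Bogomolov decomposition in characteristic $p\ge0$}, arXiv:1912.12742.

\bibitem[Pos24]{Pos24} Q. Posva, \emph{Pathological MMP singularities as $\alpha_p$-quotients}, preprint, 2024.

\bibitem[Ree89]{Ree89} D. Rees, \emph{Izumi's theorem}, in: Commutative algebra (Berkeley, 1987), MSRI Publ. 15, Springer, 1989.

\bibitem[Tem16]{Tem16} M. Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, in: Nonarchimedean and tropical geometry, Springer, 2016.

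\bibitem[XZ20]{XZ20} C. Xu and Z. Zhuang, \emph{On positivity of the CM line bundle on K-moduli spaces}, Ann. of Math. 192 (2020).

\end{thebibliography}

\end{document}
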